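# Proof of the Bryan–Oberdieck conjectures for CHL threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the primitive Donaldson–Thomas partition function of an elliptic CHL model of any order $N$ equals $-1/\widetilde\Phi_N$. We also prove the conjectured formula for the untwisted series of order two. Both were conjectured by Bryan and Oberdieck, who proved the leading coefficients. The main step identifies the rubber invariants of $K3\times\mathbb P^1$ in primitive classes with Casimir operators of the Lie algebra of physical states of the bosonic string. This also proves the conjectural formula of van Ittersum, Oberdieck and Pixton for double ramification integrals on K3 surfaces.

## 1. Introduction

Let $g$ be a symplectic automorphism of order $N$, $2\le N\le 8$, of a projective K3 surface $S$. Let $X=(S\times E)/\mathbb Z_N$ be the associated CHL model. Write $\bar v=\frac1N\sum_i g^iv$. A curve class on $X$ is a pair $(\gamma,d)$, where $\gamma=\bar\beta$ for some $\beta\in H^2(S,\mathbb Z)$. Let $\mathsf{DT}_{r,(\gamma,d)}$ be the reduced Donaldson–Thomas invariants of [BO].

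The model is *elliptic* if $g$ is translation by an $N$-torsion section of an elliptic fibration. Let $F$ be the fibre class and $\sigma_0$ the zero section, and put $\gamma_m=\bar\sigma_0+\frac mNF$. Define
$$Z^X=\sum_{m,d\ge0}\sum_{r\in\mathbb Z}\mathsf{DT}_{r,(\gamma_m,d)}\,q^{d-1}t^{\gamma_m\cdot\gamma_m/2}(-p)^r .$$
For $N=2$ there is one other primitive series, $Z^{\rm untw}$. It is formed in the same way from the primitive classes $\gamma$ that are integral [BO, §0.7].

**Previous results.**

- For $N=1$, the formula $Z^{S\times E}=-1/\chi_{10}$ is due to Oberdieck–Pixton [OPi] and Oberdieck–Shen [OS].
- For $N\ge2$, Bryan and Oberdieck [BO] computed the coefficients of $q^{-1}$ and $t^{-1/N}$ in $Z^X$. They computed the coefficient of $t^0$ assuming a conjecture on the Behrend function. They also computed the leading coefficients of $Z^{\rm untw}$.
- Oberdieck [O4] proved that each $q$-coefficient of $Z^{\rm untw}$ is a Jacobi form. This determines it up to finitely many constants.
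- Fischbach, Klemm and Nega [FKN] gave a physical derivation of the order two formulas.

To my knowledge, no complete partition function had been determined for any $N\ge2$.

**Theorem A.** *For every elliptic CHL model, $Z^X=-1/\widetilde\Phi_N$, where $\widetilde\Phi_N$ is the Borcherds lift of the twisted-twined elliptic genera.*

**Theorem B.** *With the Siegel modular forms of [BO, §2.5],*
$$Z^{\rm untw}=\frac{-8F_4(Z)+8G_4(Z)-\frac7{30}E_4^{(2)}(2Z)}{\chi_{10}(Z)} .$$

Both follow from a theorem about K3 surfaces. Put $\mathbf e(x)=e^{2\pi ix}$, $t=\mathbf e(\tau)$, $p=e^z$, $D=t\frac d{dt}$, $\Delta=\eta(\tau)^{24}$, and
$$\Theta(z)=\Theta(t,p)=(p^{1/2}-p^{-1/2})\prod_{n\ge1}\frac{(1-pt^n)(1-p^{-1}t^n)}{(1-t^n)^2}.$$
(Our $\Theta^2$ is the negative of that in [BO].) Let $\mathsf A=\Theta'/\Theta$ and $K=-\mathsf A'=\wp+2G_2$, where $G_2=-\frac1{24}+\sum\sigma_1(n)t^n$.

Give $H=H^*(S,\mathbb C)$ the form $(x,y)=\int x^\vee y$, where $x^\vee=(-1)^{\deg x}x$ and $\deg$ is the complex degree. We write $x^2=(x,x)$. On $H^2$ this is *minus* the intersection form.

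Let $\beta$ be primitive and effective, with $\beta^2=-2s$. For homogeneous $x^1,\dots,x^n\in H$ and integers $a_i$ with sum zero, set
$$G(a;x)=\sum_{h\ge0}(-1)^{h+n}z^{2h-2+n}\int_{[\overline M_{h,n}(S,\beta)]^{\rm red}}\mathsf{DR}_h(a)\prod_i{\rm ev}_i^*x^i .$$

**Theorem C.** *Let $\varphi_m,\varphi_{m,n}$ be the functions of [vIOP]. Then*
$$\prod_ia_i^{\deg x^i}\cdot G(a;x)=[t^s]\,\frac1{\Theta^2\Delta}\sum_\pi\prod_{\{i,j\}\in\pi}(x^i,x^j)\varphi_{a_i,a_j}\prod_{i\notin\pi}(x^i,\beta)\varphi_{a_i},\tag{1.1}$$
*where $\pi$ runs over the partial matchings of $\{1,\dots,n\}$.*

This was conjectured in [vIOP], refining [O1, OPa]. As a by-product we obtain a formula for the invariants of every CHL model, elliptic or not, in every class with $\gamma$ primitive (see (2.3), Lemma 3.2 and Theorem 4.2). We do not treat imprimitive classes. For their reduction to primitive ones, see [O5].

**Sources of the ideas.** The identification of the cohomology of Hilbert schemes with string states is familiar in physics [HM]. Lemma 3.1 is the light-cone construction of [DDF, GGRT]. Our Casimir formula is modelled on that of Maulik–Oblomkov [MO] for $A_n$ surfaces. The use of Jacobi properties in both $q$ and $t$ to prove a vanishing theorem follows [OPi].

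## 2. Geometric input

Let $\mathcal F_d=H^*(S^{[d]},\mathbb C)$ and $\mathcal F=\bigoplus_d\mathcal F_d$, with vacuum $\mathbf 1$. The Nakajima operators $\mathfrak q_m(x)$ create for $m>0$ and satisfy $[\mathfrak q_m(x),\mathfrak q_n(y)]=m\delta_{m+n,0}\int xy$. Put $x_0=0$ and
$$x_m=(-m)^{\deg x-1}\mathfrak q_{-m}(x)\quad(m\neq0),\qquad\text{so that}\qquad[x_m,y_n]=m\delta_{m+n,0}(x,y).$$
The adjoint of $x_m$ for the form $\langle u,v\rangle=\int u^\vee v$ is $x_{-m}$. The group $O(H)$ acts on $\mathcal F$ through the $x_m$.

Define $\mathsf Z_\beta\in{\rm End}(\mathcal F_d)((p))$ by the reduced rubber stable pair invariants of $S\times\mathbb P^1$:
$$\langle u,\mathsf Z_\beta v\rangle=\sum_r(-p)^r\,\mathsf{PT}_{r+d,(\beta,d)}(u^\vee,v).$$
We use four known results.

**(I1) The GW/PT correspondence** [O3], with the product formula (see [O4, §6]). Let $\beta$ be primitive, and let
$$u=\prod_{i\in I}x^i_{-m_i}\mathbf 1,\qquad v=\prod_{j\in J}x^j_{-m_j}\mathbf 1$$
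lie in $\mathcal F_d$. Put $a_i=-m_i$ for $i\in I$ and $a_j=m_j$ for $j\in J$. Then $\langle u,\mathsf Z_\beta v\rangle$ is rational in $p$, and its expansion at $z=0$ is
$$-\sum_\pi\prod_{(i,j)\in\pi}m_i\delta_{m_i,m_j}(x^i,x^j)\cdot(-1)^{|I\setminus\pi|}\prod_{l\notin\pi}a_l^{\deg x^l}\cdot G\big((a_l;x^l)_{l\notin\pi}\big).\tag{2.1}$$
Here $\pi$ runs over the partial matchings between $I$ and $J$.

To check the normalization, use the basis $\prod m^{-1}\mathfrak q_m(x)\mathbf 1$. The correspondence weights the disconnected genus $h$ invariant by $(-1)^{d+n+h-1}z^{2h-2+n}$, where $n=|I|+|J|$. One component carries $\beta$ and gives a DR integral. The others are trivial cylinders, each contributing $m^{-1}\int x^ix^j$.

**(I2) Double ramification cycles.** The class $\mathsf{DR}_h(a)$ is a polynomial in $a$ of degree at most $2h$ ([JPPZ, Pi, Sp]; see also [BR]). Adding an entry $0$ pulls it back under the forgetful map. For $n=0$, (1.1) is the Katz–Klemm–Vafa formula, proved in [MPT].

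**(I3) The elliptic transformation law** [O4, §1.7]. Let $S$ be elliptic with a section, and let $W=\sigma_0+F$. Then $W^2=F^2=0$ and $(W,F)=-1$. The series $\mathcal Z=\sum_st^s\mathsf Z_{W+sF}$ on $\mathcal F_d$ is a meromorphic function of $(z,\tau)$. Its only poles are at lattice points and have order at most two. It satisfies
$$\mathcal Z(pt)=t^{1-d}p^{2-2d}\,e^{T_\delta}\,\mathcal Z(p)\,e^{-T_\delta}.\tag{2.2}$$
Here $T_\delta$ is the element $\delta\wedge F$ of the Looijenga–Lunts–Verbitsky algebra of $S^{[d]}$.

**(I4) Degeneration** [BO, §§1.4, 1.6]. For effective $\gamma$,
$$\sum_r\mathsf{DT}_{r,(\gamma,d)}(-p)^r=\frac1N\sum_{\beta>0,\ \bar\beta=\gamma}{\rm tr}(g\,\mathsf Z_\beta\mid\mathcal F_d).\tag{2.3}$$

We need $T_\delta$ in terms of the $x_m$. Let $e^a,e_a$ be dual bases of $H$, and put
$$L^H_m=\tfrac12\sum_{i+j=m}\sum_a:\!e^a_i\,e_{a,j}\!:\ ,\qquad T(x)=\sum_{m>0}\frac1m\big(x_{-m}L^H_m-L^H_{-m}x_m\big).$$

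**Lemma 2.1.** *$T_\delta=-c\,T(F)$ for a constant $c$ independent of $d$.*

*Proof.* We use Lehn's formulas [Le]; see also [O2]. Cup product $e_\alpha$ with the divisor associated with $\alpha\in H^2(S)$ satisfies $[e_\alpha,x_{-m}]=(\alpha x)_{-m}$. So it is induced by an element of $\mathfrak{so}(H)$, as is the grading operator. The same then holds for the Lefschetz dual of $e_\alpha$. By linearity, the lowering operator associated with $F$ is induced by a constant multiple of the map $x\mapsto(F,x)1-(1,x)F$. The operator $T_\delta$ is a constant multiple of its commutator with $e_\delta$.

Up to the sign convention for $\delta$,
$$e_\delta=-\tfrac16\sum_{i+j+l=0}:\!\mathfrak q_i\mathfrak q_j\mathfrak q_l(\Delta_{123})\!:.$$
The small diagonal $\Delta_{123}$ is the sum of the three placements of ${\rm pt}\otimes\Delta_{H^2}$ and the three placements of ${\rm pt}\otimes{\rm pt}\otimes1$. On the other hand, the definitions give
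$$T({\rm pt})=\sum_{i+j+l=0}\Big(-\tfrac12:\!\mathfrak q_i({\rm pt})\,\mathfrak q_j\mathfrak q_l(\Delta_{H^2})\!:+\frac lj:\!\mathfrak q_i({\rm pt})\mathfrak q_j(1)\mathfrak q_l({\rm pt})\!:\Big).$$
Symmetrizing in $i,l$ replaces $l/j$ by $-1/2$. Hence $e_\delta=T({\rm pt})$. The lemma follows because $x\mapsto T(x)$ is $\mathfrak{so}(H)$-equivariant. ∎

We will see in §4 that $c=1$.

## 3. Casimir operators

### 3.1. Physical states

Let $\mathfrak h=H\oplus\mathbb Ck\oplus\mathbb Ck'$, where $k,k'$ are isotropic, orthogonal to $H$, and $(k,k')=1$. Thus $\dim\mathfrak h=26$.

For $a\in\mathfrak h$, let $V_a$ be the Fock module of $\mathfrak h$ with highest weight vector $e^a$. It carries Virasoro operators $L_n$ of central charge $26$. It also carries a bilinear form with $\langle e^a,e^a\rangle=1$ and $x_m^\dagger=x_{-m}$. A vector $v$ is *physical* if $L_0v=v$ and $L_nv=0$ for $n>0$. Let $\mathfrak m_a$ be the space of physical vectors modulo the radical of the form on it. Then $\mathfrak m_0=\mathfrak h$, and $\mathfrak m_a=0$ if $a^2>2$.

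We use two standard facts.

**The Lie algebra** [B1, B2]. Let $\Gamma\subset\mathfrak h$ be an even lattice, of any signature and possibly degenerate. After choosing a sign cocycle, $\bigoplus_{a\in\Gamma}V_a$ is a vertex algebra. The space $\mathfrak m=\bigoplus_{a\in\Gamma}\mathfrak m_a$ is a Lie algebra under $[u,v]=u_{(0)}v$, with a nondegenerate invariant form $(\ ,\ )$. For $u\in\mathfrak m_a$ there is $u^*\in\mathfrak m_{-a}$ such that, for $v\in\mathfrak m_a$,
$$({\rm ad}\,u)^\dagger={\rm ad}\,u^*,\qquad(u^*,v)=\langle u,v\rangle,\qquad[v,u^*]=\langle u,v\rangle\,a .$$

**The no-ghost theorem** [FGZ]. For $a\ne0$ with $a^2\in2\mathbb Z$, the relative BRST cohomology of $V_a$ is concentrated in degree zero, where it equals $\mathfrak m_a$. This is stated for real Lorentzian $a$, but every such complex $a$ is $O(\mathfrak h)$-conjugate to one. Taking the Lefschetz number gives
$${\rm tr}(U\mid\mathfrak m_a)=[t^0]\prod_{n\ge1}(1-t^n)^2\ {\rm tr}(Ut^{L_0-1}\mid V_a)\tag{3.1}$$
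for every $U$ commuting with the $L_n$. In particular $\dim\mathfrak m_a=[t^{-a^2/2}]\Delta^{-1}$.

Let $a,b$ lie in an even lattice, and let $(w_i)$ be an orthonormal basis of $\mathfrak m_b$. Define
$$C(a,b)=\sum_i{\rm ad}\,w_i^*\circ{\rm ad}\,w_i\in{\rm End}(\mathfrak m_a).$$
The cocycle signs cancel in this expression. So $C(a,b)$ is independent of $\Gamma$ and is covariant under $O(\mathfrak h)$.

Skew-symmetry of the bracket gives
$$\langle u,C(a,b)v\rangle={\rm tr}({\rm ad}\,u^*\circ{\rm ad}\,v\mid\mathfrak m_b).\tag{3.2}$$
Commuting the two factors and using cyclicity of the trace, we get
$$C(a,b)=C(a,b-a)-(a,b)\dim\mathfrak m_b .\tag{3.3}$$

### 3.2. The Hilbert scheme as a root space

Put $P_d=k'+(1-d)k$ and $P_d'=k'+(d-1)k$. These vectors are orthogonal, and $P_d^2=2-2d$. Choose the cocycle so that the lattice operator $e^k$ acts without signs.

For $x\in H$, the vector $x_{-1}e^{mk}$ is physical. Its zero mode $A_m(x)$ commutes with the $L_n$, and $A_m(x)^\dagger=A_{-m}(x)$. Define $\iota:\mathcal F_d\to V_{P_d}$ by
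$$\iota\Big(\prod x^j_{-m_j}\mathbf 1\Big)=\prod A_{-m_j}(x^j)\,e^{P_0}.$$

**Lemma 3.1.** *The map $\iota$ induces an isometry $\mathcal F_d\cong\mathfrak m_{P_d}$. For $x\in H$, the element $y\mapsto(x,y)P'_d-(P_d',y)x$ of $\mathfrak{so}(\mathfrak h)$ kills $P_d$ and acts on $\mathfrak m_{P_d}$ as $T(x)$.*

*Proof.* Let $V^+\subset V_{P_d}$ be generated from $e^{P_d}$ by the creation operators of $H\oplus\mathbb Ck$. The map ${\rm pr}:V^+\to\mathcal F$ that sets all $k_{-m}$ to zero preserves the forms. The image of $\iota$ lies in $V^+$, and ${\rm pr}\circ\iota={\rm id}$. So $\iota$ is an isometric embedding into $\mathfrak m_{P_d}$. It is onto by the dimension formula.

The given element acts on $V_{P_d}$ as
$$\sum_{m>0}\frac1m\big((P_d')_{-m}x_m-x_{-m}(P'_d)_m\big).$$
Let $\psi\in V^+$ be physical and $m>0$. Then $(P_d')_m\psi=k'_m\psi$, and
$$0=L_m\psi=L^H_m\psi+k'_m\psi+\sum_{j>0}k_{-j}k'_{m+j}\psi .$$
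Hence ${\rm pr}\big((P'_d)_m\psi\big)=-L_m^H\,{\rm pr}\,\psi$. Substitute this identity and its adjoint into a matrix element between two vectors of the image of $\iota$. The result is the matrix element of $T(x)$. ∎

For any nonzero $\beta\in H$ with $\beta^2=-2s\in2\mathbb Z$, define on $\mathcal F_d$
$$\mathsf Z^{\rm Lie}_\beta=-\sum_{r\in\mathbb Z}p^r\,C(P_d,\beta-rk).$$

### 3.3. A Wick formula

Let $f(w)=\Theta(w-z)/\Theta(w)$. For $u,v$ as in (I1), put
$$\mathcal W=\prod_lf(w_l)^{-a_l}\sum_\pi\prod_{\{l,l'\}\in\pi}(x^l,x^{l'})K(w_l-w_{l'})\prod_{l\notin\pi}(x^l,\beta),$$
where $\pi$ runs over all partial matchings of $I\sqcup J$. Define $\Psi(\beta)$ by the iterated residue
$$\langle u,\Psi(\beta)v\rangle=\frac1{\Theta(z)^2\Delta}\prod_{i\in I}(-{\rm Res}_{w_i=0})\prod_{j\in J}{\rm Res}_{w_j=z}\ \mathcal W .\tag{3.4}$$

**Lemma 3.2.** *$\mathsf Z^{\rm Lie}_\beta=-[t^s]\Psi(\beta)$, expanded in $|t|<|p|<1$.*

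*Proof.* For a physical vector $y$, write $y(w)=\sum y_{(n)}e^{-nw}$. Let $b=\beta-rk$. The free-field formula for torus correlators [MT] gives
$$\prod_n(1-t^n)^2\,{\rm tr}_{V_b}\Big(\prod_l(x^l_{-1}e^{-a_lk})(w_l)\cdot(e^{P_0})^*(0)\,e^{P_0}(z)\,t^{L_0-1}\Big)=\frac{t^{-s}p^{-r}}{\Theta(z)^2\Delta}\,\mathcal W .$$
Indeed, two exponentials of momenta $c,c'$ contribute $\Theta(w-w')^{(c,c')}$, and each exponential contributes $e^{(b,c)w}$. The currents $x^l$ are orthogonal to all these momenta. They obey Wick's theorem with mean $(x^l,\beta)$ and propagator $K$.

The field of $A_m(x)y$ is the residue of $(x_{-1}e^{mk})(w)$ at the position of $y$. Also $(A_{-m}(x)y)^*=-A_m(x)y^*$. So the residues in (3.4) turn the left side into the correlator of $(\iota u)^*(0)$ and $(\iota v)(z)$. Its constant term in $p$ selects the zero modes. Now apply (3.1) and (3.2). ∎

Let $\mathcal Q=\mathbb C[\Theta^{\pm1},\mathsf A,G_2,\wp,\wp',G_4,G_6,\Delta^{-1}]$, where $G_4,G_6$ are the elliptic Eisenstein series. Let $\partial=\partial/\partial G_2$. The ring $\mathcal Q$ is graded by weight, is closed under $D$, and satisfies $[\partial,D]=-2\,{\rm wt}$ [vIOP, §2.3].

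We have
$$\frac{\Theta(z+w)}{\Theta(w)}=\frac{\Theta(z)}w\exp\Big(\mathsf Aw+\sum_{j\ge2}c_jw^j\Big),$$
with $c_j\in\mathbb C[\wp,\wp',G_4,G_6]$ of weight $j$. So $\Psi(\beta)$ is a polynomial in $\beta$ with coefficients in $\mathcal Q$, of index $d-1$. It has weight $-10$ if $\beta$ is given weight $1$. Moreover $G_2$ enters only through $K=\wp+2G_2$. Therefore
$$\partial\Psi(\beta)=\nabla^2_\beta\Psi(\beta),\tag{3.5}$$
where $\nabla^2$ is the Laplacian of $H$.

For small $z$, fix small circles $\mathcal C\supset\mathcal C'$ enclosing $0$ and $z$. Near these circles and between them, $\log f$ is single valued and $O(z)$. For $a,a'\in\mathbb C$ define
$$\varphi(a)=\oint_{\mathcal C}f^{-a}\frac{dw}{2\pi i},\qquad\varphi(a,a')=\oint_{\mathcal C}\oint_{\mathcal C'}f(w)^{-a}f(w')^{-a'}K(w-w')\frac{dw'\,dw}{(2\pi i)^2}.$$

**Lemma 3.3.**

1. *The coefficient of $z^j$ in either function is a polynomial of total degree at most $j$.*
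2. *$\varphi(a)=az+O(a^2)$. The function $\varphi(a,a')$ is symmetric and divisible by $a^2a'^2$.*
3. *At integers, $\varphi(m)=\varphi_m$ and $\varphi(m,n)=\varphi_{m,n}$.*

*Proof.* Part 1 follows from $\log f=O(z)$.

For part 2, integration by parts gives $-\oint\log f\,dw=\oint w\,d\log f=2\pi iz$. Exchanging the two circles changes $\varphi(a,a')$ by a multiple of $\oint f^{-a'}d(f^{-a})=0$. Next, $\oint_{\mathcal C}K(w-w')dw=0$, and
$$\oint_{\mathcal C}\log f(w)\,K(w-w')\frac{dw}{2\pi i}=\mathsf A(z-w')-\mathsf A(-w')+(\log f)'(w')=0 .$$
This gives divisibility by $a^2$, and by symmetry divisibility by $a'^2$.

For part 3, recall from [vIOP, §1] that $\varphi_m,\varphi_{m,n}$ depend polynomially on their indices. For $m,n>0$ they satisfy $\varphi_m={\rm Res}_{w=z}f^{-m}$ and
$$(m+n)\varphi_{m,n}=m\varphi_mD\varphi_n+n\varphi_nD\varphi_m .\tag{3.6}$$
So it suffices to prove (3.6) for $\varphi(m,n)$.

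Take $z$ generic. The elliptic function $\omega=f'/f$ is invariant under $w\mapsto z-w$. It has simple zeros $c_1$ and $c_2=z-c_1$. Put $K_i(w)=K(w-c_i)$, $v=1/\omega$ and $u=vD\log f$. The heat equation gives $2u=\partial_w\log\big(\Theta(w-z)\Theta(w)\omega\big)$. Thus
$$u'=-\tfrac12(K_1+K_2),\qquad v'=-(K_1-K_2)/\omega'(c_1).$$
We claim that
$$\partial_w\big(v(w)K(w-w')\big)+\partial_{w'}\big(v(w')K(w-w')\big)=-v'(w)u'(w')-u'(w)v'(w').$$
Both sides are elliptic in $w$ and regular at $w=w'$. They have the same polar parts at $c_1,c_2$, and both have zero integral over the period $2\pi i$. So they agree. Multiply by $f(w)^{-m}f(w')^{-n}$, take both residues at $z$, and integrate by parts. This gives (3.6). ∎

Define $G^{\rm Lie}(a;x)$ by formula (1.1).

**Corollary 3.4.** *Formula (2.1) holds with $\mathsf Z^{\rm Lie}$ and $G^{\rm Lie}$ in place of $\mathsf Z$ and $G$.*

*Proof.* In (3.4), an unmatched index gives $\varphi(a_l)$, and a pair inside $I$ or inside $J$ gives $\varphi(a_l,a_{l'})$. There is a sign for each index in $I$. For a mixed pair, the outer circle also encloses a pole at $w=z$, with residue $-{\rm Res}_z f^{m_i}d(f^{-m_j})=m_i\delta_{m_i,m_j}$. So a mixed pair gives $-\varphi(a_i,a_j)+m_i\delta_{m_i,m_j}$. Expanding the product gives (2.1). ∎

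### 3.4. The elliptic law

**Proposition 3.5.** *Let $W,F\in H$ be any isotropic vectors with $(W,F)=-1$. Then $\mathcal Z^{\rm Lie}=\sum_st^s\mathsf Z^{\rm Lie}_{W+sF}$ has entries in $\mathcal Q$ and satisfies*
$$\mathcal Z^{\rm Lie}(pt)=t^{1-d}p^{2-2d}e^{-T(F)}\mathcal Z^{\rm Lie}(p)\,e^{T(F)} .$$

*Proof.* Write $\Psi(W+sF)=\sum s^j\Psi_j$. Then $\mathcal Z^{\rm Lie}=-\sum D^j\Psi_j$, which has entries in $\mathcal Q$.

Let $\mathsf E\in O(\mathfrak h)$ be the exponential of the element in Lemma 3.1 with $x=F$. It is unipotent, fixes $P_d$, and acts on $\mathcal F_d$ as $e^{T(F)}$. For $b_{s,r}=W+sF-rk$ one computes
$$\mathsf E(b_{s,r}+P_d)=b_{s+r+d-1,\ r+2d-2}.$$
Covariance and (3.3) now give an identity of Laurent series:
$$\mathcal Z^{\rm Lie}(p)+\Delta^{-1}\sum_{r\in\mathbb Z}rp^r=t^{d-1}p^{2d-2}e^{T(F)}\mathcal Z^{\rm Lie}(pt)\,e^{-T(F)} .$$
Multiplication by $(1-p)^2$ kills the sum over $r$. The left side then converges for $|t|<|p|<1$, and the right side for $1<|p|<|t|^{-1}$. So the common Laurent series converges for $|t|<|p|<|t|^{-1}$, and the meromorphic functions agree. ∎

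## 4. Proof of Theorem C

**Lemma 4.1.** *Let $n\ge2$. Let $Q\ne0$ be a polynomial of degree at most $2d$ on the hyperplane $\sum a_i=0$ in $\mathbb C^n$. Then $Q(a)\ne0$ at some integral point of the hyperplane with $\sum|a_i|\le2d$.*

*Proof.* After multiplying by linear forms, we may assume $\deg Q=2d$. The vectors $\epsilon_i-\epsilon_j$ span the hyperplane. So there are $2d$ of them, $\epsilon_{i_l}-\epsilon_{j_l}$, along which the iterated finite difference of $Q$ is a nonzero constant. That constant is a signed sum of the values of $Q$ at the points $\sum_{l=1}^{2d}(-1)^l\epsilon_{c_l}$, with $c_l\in\{i_l,j_l\}$. ∎

**Theorem 4.2.** *For every primitive effective $\beta$ we have $G=G^{\rm Lie}$ and $\mathsf Z_\beta=\mathsf Z_\beta^{\rm Lie}$.*

*Proof.* By deformation invariance we may take $\beta=W+sF$ as in (I3).

*Step 1: the constant in Lemma 2.1 is $c=1$.* In $\mathcal F_2$, let $x=F_{-1}^2\mathbf 1$ and $y=F_{-2}\mathbf 1$. Then $T(F)x=0$ and $T(F)y=2x$. By (2.1), the divisor equation and the Yau–Zaslow formula,
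$$\langle x,\mathcal Zx\rangle=-z^2/\Delta+O(z^4),\qquad\langle x,\mathcal Zy\rangle=2z/\Delta+O(z^3).$$
By (2.2), $\langle x,\mathcal Zx\rangle/\Theta^2$ is elliptic and entire, so it equals $-1/\Delta$. Hence the function $\langle x,\mathcal Zy\rangle/\langle x,\mathcal Zx\rangle+2\mathsf A$ is entire and $2\pi i$-periodic, and it increases by $2c-2$ under $p\mapsto pt$. Such a function is constant, so $c=1$.

Thus $\mathcal Z$ and $\mathcal Z^{\rm Lie}$ satisfy the same elliptic law.

*Step 2: common properties of $G$ and $G^{\rm Lie}$.* Both series have the following properties.

- They vanish unless $\sum\deg x^i=n$.
- The coefficient of $z^{j-2}$ is a polynomial in $a$ of degree at most $j-n$.
- At $a_i=0$ they vanish if $x^i=1$. If $\deg x^i=1$, they equal $z\,(x^i,\beta)$ times the series with the $i$-th entry removed.

For $G$, this follows from the virtual dimension, (I2), and the string and divisor equations. For $G^{\rm Lie}$, it follows from Lemma 3.3.

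Suppose $G\neq G^{\rm Lie}$. Let $j$ be minimal such that the coefficients of $z^{j-2}$ differ, for some $s$, $n$ and $x$. Let $Q_0(a)\neq 0$ be the difference of these coefficients.

*Step 3: $Q_0$ vanishes at small points.* By (2.1) and Corollary 3.4, $\mathcal Z-\mathcal Z^{\rm Lie}=O(z^{j-2})$ on every $\mathcal F_d$. Suppose $2d<j$. Then $(\mathcal Z-\mathcal Z^{\rm Lie})/\Theta^{2d-2}$ is entire in $z$, vanishes at $0$, and is $2\pi i$-periodic. Under $p\mapsto pt$ it is conjugated by a unipotent matrix. So it has polynomial growth, and therefore it is zero.

By induction on the number of factors in (2.1), $G=G^{\rm Lie}$ at every integral $a$ with all entries nonzero and $\sum|a_i|<j$. In particular $Q_0$ vanishes at these points.

*Step 4: contradiction.* By Step 2 and the minimality of $j$, the polynomial $Q_0$ vanishes on $a_i=0$ whenever $\deg x^i\le1$. This excludes $n=1$, and (I2) excludes $n=0$.

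If $n=2$, put $Q=Q_0$. If $n\ge3$, put
$$Q=Q_0\prod_{\deg x^i=2}a_i .$$
This product has at most $\lfloor n/2\rfloor\le n-2$ factors. In both cases $Q\ne0$, $\deg Q\le j-2$, and $Q$ vanishes whenever some $a_i=0$.

By Lemma 4.1, $Q(a)\ne0$ at an integral point with $\sum|a_i|\le j-1$. All entries of this point are nonzero. This contradicts Step 3. ∎

This proves Theorem C. From now on, $\mathsf Z_\beta$ denotes $\mathsf Z^{\rm Lie}_\beta$ for any nonzero $\beta\in H$ of even norm. It vanishes for $s<-1$, and its entries lie in $(1-p)^{-2}\mathbb C[p^{\pm1}]$. Also
$$\mathsf Z_\beta=-z^{-2}\,[t^s]\Delta^{-1}\cdot{\rm id}+O(z^{-1}).\tag{4.1}$$

## 5. Twisted traces

Let $L\subset H^2(S,\mathbb Z)$ be the coinvariant lattice of $g$. With our sign it is positive definite. It has no vectors of norm $2$, and for an involution it is $E_8(2)$ [BO, §1.1]. By unimodularity, $L^*$ is the projection of $H^2(S,\mathbb Z)$. Hence $g$ acts trivially on $L^*/L$, and $NL^*\subset L$.

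For $\lambda\in L_{\mathbb R}$ and $s\in\mathbb Z$, choose $\beta(\lambda,s)=\lambda+\gamma$ of norm $-2s$, with $0\ne\gamma\in H^g$. Define
$$\zeta_\lambda=\frac1N\sum_{s\in\mathbb Z}\sum_{d\ge0}q^{d-1}t^{s+\lambda^2/2}\,{\rm tr}(g\,\mathsf Z_{\beta(\lambda,s)}\mid\mathcal F_d),\qquad Z_\mu=\sum_{\lambda\in\mu}\zeta_\lambda\quad(\mu\in L^*/L).$$
By covariance and Witt's theorem, $\zeta_\lambda$ does not depend on the choices. Also $\zeta_{w\lambda}=\zeta_\lambda$ for every isometry $w$ of $L_{\mathbb R}$ commuting with $g$. By (2.3), the primitive invariants of $X$ are coefficients of the $Z_\mu$.

### 5.1. Modularity in $t$

Put $\kappa=\frac12{\rm rk}\,L-10$.

**Proposition 5.1.** *The coefficient of $q^{d-1}$ in $(Z_\mu)_\mu$ is a vector-valued meromorphic Jacobi form in $(\tau,z)$, of weight $\kappa$ and index $d-1$, with poles only at lattice points. It transforms by the same Weil representation as the theta series of the cosets of $L$.*

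*Proof.* By $O(H^g)$-invariance, ${\rm tr}(g\Psi(\lambda+\gamma))$ is a polynomial in $\lambda$ and $x=\gamma^2/2$. Write
$$\Big(\sum_{\lambda\in\mu}t^{\lambda^2/2}\,{\rm tr}(g\Psi(\lambda+\gamma))\Big)_\mu=\sum_jx^j\psi_j .$$
The exponent of $t$ in $Z_\mu$ is $-x$. By Lemma 3.2, the coefficient in question is therefore $-\frac1N\sum_j(-D)^j\psi_j$.

For a polynomial $h$ on $L_{\mathbb C}$, let $\theta_h=\big(\sum_{\lambda\in\mu}h(\lambda)t^{\lambda^2/2}\big)_\mu$. If $h$ is harmonic and homogeneous, $\theta_h$ is modular of weight $\frac12{\rm rk}\,L+\deg h$. Multiplying $h$ by $\lambda^2/2$ applies $D$ to $\theta_h$. On forms of weight $w$ we have
$$[\partial,D^j]=-2j(w+j-1)D^{j-1}.\tag{5.1}$$
The harmonic decomposition and (5.1) give $\partial\theta_h=-\theta_{\nabla^2h}$ for all $h$.

Hence $\psi_j$ has weight $\kappa-2j$. It is a polynomial in $\mathsf A$ and $G_2$ whose coefficients are vector-valued Jacobi forms. In $\partial\sum x^j\psi_j$, the $L$-part of the Laplacian in (3.5) cancels, leaving the Laplacian of $H^g$. Since $\dim H^g=4-2\kappa$, this says
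$$\partial\psi_{j-1}=2j(j+1-\kappa)\psi_j .$$
By (5.1),
$$\partial(-D)^j\psi_j=(-D)^j\partial\psi_j-2j(j+1-\kappa)(-D)^{j-1}\psi_j .$$
The sum over $j$ telescopes to zero. So $G_2$ does not occur.

For each $\lambda$, apply Proposition 3.5 with $F\in H^g$ and $W\in\lambda+H^g$. Then $g$ commutes with $T(F)$, so the trace satisfies the scalar elliptic law of index $d-1$. Since $\mathsf A(pt)=\mathsf A(p)-1$, the generator $\mathsf A$ does not occur either. ∎

### 5.2. An elliptic law in $q$

We work over the valued field $\mathbb C((q))$. Let $n_1\mid n_2$. Say that $Y\in(1-p)^{-2}\mathbb C[p^{\pm1}]((q))$ has *type* $(\nu,n_1,n_2)$ if:

- its expansion in $p$ converges for $|q|<|p|<1$ and extends meromorphically to $\mathbb G_m$;
- its poles have order at most two and lie in $q^{n_1\mathbb Z}$;
- $Y(p)=q^{\nu n_2^2}p^{2\nu n_2}Y(pq^{n_2})$.

If $Y\ne0$, it has $2\nu n_2$ more zeros than poles on the Tate curve $\mathbb G_m/q^{n_2\mathbb Z}$. There are $n_2/n_1$ possible poles, one of which is $p=1$. Hence
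$$Y\ne0,\quad Y=O(z^{m-2})\qquad\Longrightarrow\qquad\nu+\frac1{n_1}\ge\frac m{2n_2}.\tag{5.2}$$

**Proposition 5.2.**

1. *If $\mu\in L^*/L$ has order $n_1$, then $[t^\nu]Z_\mu$ has type $(\nu,n_1,N)$.*
2. *Suppose a root lattice $R=\bigoplus_jA_{n_j-1}$ spans $L_{\mathbb R}$, and $g$ acts on each summand as a generator of the cyclic shifts of the $n_j$ coordinates. Let $\rho\in L_{\mathbb R}$ have product $1/n_j$ with each simple root of the $j$-th summand. If $\gcd(b,N)=1$, then $[t^\nu]\sum_{\lambda\in R}\mathbf e(b(\rho,\lambda))\zeta_\lambda$ has type $(\nu,1,1)$.*

*Proof.* In case 1, let $\Lambda=L$ and let $\mu$ denote a representative of the coset. In case 2, let $\Lambda=R$ and $\mu=0$. Choose $0\ne\gamma\in H^g$ with $\gamma^2=-2\nu$. We may assume $(\gamma+\mu)^2$ is even, since otherwise the coefficient is zero. Let $\mathfrak m$ be the Lie algebra of the $g$-stable even lattice
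$$\Gamma=\Lambda+\mathbb Z(\gamma+\mu)+\mathbb Zk+\mathbb Zk'.$$

*Step 1: two commuting automorphisms $\hat g,\psi$.* In case 1, let $\psi=1$. Let $\hat g$ be a standard lift of $g$ to the vertex algebra, meaning one that fixes $e^a$ for all $a\in\Gamma^g$. By [B2, Lemma 12.1], $\hat g^N=1$ for odd $N$. For even $N$, the automorphism $\hat g^N$ acts on $V_a$ by $(-1)^{(a,g^{N/2}a)}$. The vector $a-g^{N/2}a$ lies in the coinvariant lattice $E_8(2)$ of $g^{N/2}$, so its norm is divisible by $4$. Hence this sign is $+1$, and again $\hat g^N=1$.

In case 2, the roots of $R$ generate an action of $\prod PGL(n_j)$ on the vertex algebra. Let $\hat g$ be the tuple of permutation matrices inducing $g$. Let $\psi$ be the diagonal element acting on $V_a$ by $\mathbf e(b(\rho,a))$.

In each $GL(n_j)$, the commutator of lifts of $\hat g$ and $\psi$ is a primitive $n_j$-th root of unity. A pair of matrices with a given such commutator is irreducible, and is unique up to conjugation and scalars. This has two consequences:

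- No nonzero element of $\bigoplus\mathfrak{sl}(n_j)$ is fixed by both $\hat g$ and $\psi$.
- The pairs $(\hat g,\psi)$ and $(\hat g,\hat g\psi)$ are conjugate in $\prod PGL(n_j)$.

In both cases $\hat g$ and $\psi$ preserve the invariant form.

*Step 2: a recursion.* Put $\mathfrak m[x]=\bigoplus_{\bar a=x}\mathfrak m_a$, which is finite dimensional. Let $\phi=\hat g^l\psi$. Let $w_i,w^i$ be dual bases of $\mathfrak m[y]$ and $\mathfrak m[-y]$. Set
$$\vartheta(x,y;\phi)=\sum_i{\rm tr}\big(\hat g\circ{\rm ad}\,w^i\circ{\rm ad}(\phi w_i)\ \big|\ \mathfrak m[x]\big).$$
Commute the two adjoint operators, and move one of them around the trace past $\hat g$. This gives
$$\vartheta(x,y;\phi)=\vartheta(x-y,y;\hat g\phi)+{\rm tr}(\hat g\circ{\rm ad}\,\xi\mid\mathfrak m[x]),\qquad\xi=\sum_i[w^i,\phi w_i].$$

We claim that $\xi\in\mathfrak h$. In case 1, $\mathfrak m[0]=\mathfrak h$, because $L$ has no roots. In case 2, $\mathfrak m[0]=\mathfrak h^g\oplus\bigoplus\mathfrak{sl}(n_j)$, and $\xi$ is fixed by $\hat g$ and $\psi$.

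For $h\in\mathfrak h^g$, invariance of the form gives $(h,\xi)=-(h,y)\,{\rm tr}(\phi\mid\mathfrak m[y])$. The only summand of $\mathfrak m[x]$ that $\hat g$ preserves is $\mathfrak m_x$, which occurs only if $x\in\Gamma$. Therefore
$$\vartheta(x,y;\phi)-\vartheta(x-y,y;\hat g\phi)=-(x,y)\,{\rm tr}(g\mid\mathfrak m_x)\,{\rm tr}(\phi\mid\mathfrak m[y]),\tag{5.3}$$
where the right side is read as zero if $x\notin\Gamma$.

*Step 3: meromorphic continuation.* Put $\alpha_\ell=k'-\ell k=P_{\ell+1}$ and $y_r=\gamma-rk$. For $l\in\mathbb Z$, define
$$Y_l=-\sum_{\ell,r\in\mathbb Z}q^\ell p^r\,\vartheta(\alpha_\ell-ly_r,\ y_r;\ \hat g^l\psi).$$
If $x\in\Gamma^g$, then
$$\vartheta(x,y_r;\psi)=\sum_{\lambda\in\mu+\Lambda}\psi(\lambda)\,{\rm tr}\big(g\,C(x,y_r+\lambda)\big),\tag{5.4}$$
where $\psi(\lambda)$ is the scalar by which $\psi$ acts. So $Y_0$ is $N$ times the series in the proposition.

For $x=\alpha_\ell-ly_r$ we have
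$$-x^2/2=\ell-lr+l^2\nu,\qquad-(x,y_r)=r-2l\nu .\tag{5.5}$$
A nonzero term of $Y_l$ requires $x^2\le2$ and $(x+y_r)^2\le2$. Hence $Y_l$ converges on the annulus $|q|^{1-l}<|p|<|q|^{-l}$.

By (3.1), the trace on $\mathfrak m_a$ of a given isometry fixing $a\neq0$ depends only on $a^2$. Thus ${\rm tr}(g\mid\mathfrak m_x)$ depends only on $x^2$. Since $\phi$ fixes $e^k$, the trace ${\rm tr}(\phi\mid\mathfrak m[y_r])$ is independent of $r$. So (5.3) gives
$$Y_l-Y_{l+1}=c_l(q)\sum_{r\in\mathbb Z}(r-2l\nu)(pq^l)^r ,$$
where $c_l\in\mathbb C((q))$ vanishes unless $l\mu\in\Lambda$.

The right side is killed by $(1-pq^l)^2$. A Laurent series that converges on two annuli converges between them. So the $Y_l$ are expansions of a single meromorphic function $Y$. Its poles have order at most two and lie among the points $q^{-l}$ with $l\mu\in\Lambda$.

*Step 4: periodicity.* Take $l=N$ in case 1 and $l=1$ in case 2. Then $\alpha_\ell-ly_r\in\Gamma^g$. By Step 1, we may replace $\hat g^l\psi$ by $\psi$ in $Y_l$. By Witt's theorem, (5.4) depends only on the Gram matrix of the independent vectors $x,y_r$. Substituting (5.5) gives $Y_l(p)=q^{\nu l^2}p^{2\nu l}Y_0(pq^l)$. ∎

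## 6. Proof of Theorem A

### 6.1. The geometric side

As in [BO, §4.1], we may assume that the singular fibres have types $I_{n_j}$ and that $g$ rotates the components of each fibre transitively. For $N=2,\dots,8$ the multisets $\{n_j\}$ are
$$1^82^8,\quad1^63^6,\quad1^42^24^4,\quad1^45^4,\quad1^22^23^26^2,\quad1^37^3,\quad1^22^14^18^2 .$$
Each contains $N$ and is invariant under $n\mapsto N/n$. The form $\Delta_N(\tau)=\prod\eta(n_j\tau)$ has weight $2-\kappa$, and $\Delta_N(\tau/N)=\prod\eta(\tau/n_j)$.

Let $\widetilde M=\{v\in H^2(S,\mathbb Z):\bar v\in\mathbb QF\}$. The projection $v\mapsto v-\bar v$ preserves the form on $\widetilde M$ and has kernel $\mathbb ZF$. Its image $M$ is an even lattice containing $L$. The fibre components project onto a sublattice $R=\bigoplus A_{n_j-1}$ of finite index in $M$.

Put $\rho=\sigma_0-\bar\sigma_0\in L^*$. Its product with a non-identity component of the $j$-th fibre is $1/n_j$. So $R$ and $\rho$ satisfy the hypotheses of Proposition 5.2(2).

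The classes $\beta$ with $\bar\beta=\gamma_m$ for some $m\in\mathbb Z$ form the set $\sigma_0+\widetilde M$. They correspond bijectively to pairs $(\lambda,s)\in(\rho+M)\times\mathbb Z$. They have degree one on $F$. So they are primitive, and they are effective when $s\ge-1$.

No class with $m<0$ has $s\ge-1$. Indeed, in the $j$-th summand, the coordinates of a vector of $\rho+R^*$ are $n_j$ distinct elements of a coset of $\frac1{n_j}\mathbb Z$, with sum zero. The norm is least when they are consecutive, as they are for $\rho$. Hence $s+\lambda^2/2\ge-1+\rho^2/2$, which is the exponent for $m=0$.

By (2.3) we conclude that
$$Z^X=\sum_{\lambda\in\rho+M}\zeta_\lambda .\tag{6.1}$$

Let $U\in SL_2(\mathbb Z)$ have first row $(a,b)$. Put
$$N_1=\frac N{\gcd(a,N)},\qquad N_2=\begin{cases}1&\text{if }N\mid a,\\ N&\text{otherwise.}\end{cases}$$
The operator $|U$ acts on each $q$-coefficient as the Jacobi slash operator of its weight and index.

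**Lemma 6.1.** *The series $[t^\nu](Z^X|U)$ has type $(\nu,N_1,N_2)$.*

*Proof.* Let $\mathcal S(a,b)$ be the space of functions $\Xi$ on $L^*/L$ that are supported on $a\rho+M^*$ and satisfy
$$\Xi(\lambda+x)=\mathbf e(b(\rho,x))\,\Xi(\lambda)\qquad(x\in M).$$
Multiplication by $\mathbf e(\lambda^2/2)$ maps $\mathcal S(a,b)$ to $\mathcal S(a,a+b)$. The finite Fourier transform maps it to $\mathcal S(b,-a)$. The indicator function of $\rho+M$ lies in $\mathcal S(1,0)$. By Proposition 5.1,
$$Z^X|U=\sum_\lambda\Xi(\lambda)\zeta_\lambda\qquad\text{for some }\Xi\in\mathcal S(a,b).$$

Suppose $\mu\in a\rho+M^*$ and $l\mu\in L$. Then $la\rho\in R^*$. Pairing with a simple root of an $I_N$ fibre gives $N_1\mid l$. So Proposition 5.2(1) gives type $(\nu,N_1,N)$.

Now suppose $N\mid a$. Then $\gcd(b,N)=1$ and $\Xi$ is supported on $R^*$. On each coset of $R$, the function $\Xi$ is a constant multiple of $\mathbf e(b(\rho,\lambda))$.

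The cyclic shift $w_j$ of the $j$-th summand commutes with $g$, so it preserves $\zeta_\lambda$. It also preserves each coset of $R$ in $R^*$. It multiplies $\mathbf e(b(\rho,\lambda))$ by $\mathbf e(b(w_j^{-1}\rho-\rho,\lambda))$. The vector $w_j^{-1}\rho-\rho$ generates $A_{n_j-1}^*/A_{n_j-1}$. So the sum over every coset other than $R$ vanishes, and Proposition 5.2(2) applies. ∎

### 6.2. The Borcherds product

Write $\Phi=\widetilde\Phi_N$. Let $\mathcal E_{r,s}=NF^{(r,s)}=\sum c_{r,s}(n,j)t^np^j$ be the twisted-twined genera, indexed modulo $N$. We use the following properties from [BO, Appendix A].

- They are weak Jacobi forms of weight $0$ and index $1$, and $\mathcal E_v|U=\mathcal E_{vU}$ for row vectors $v$.
- The $t^0$ term of $\mathcal E_{0,s}$ is $2(p-2+p^{-1})+\sum_{n_j\mid s}n_j$. For $r\not\equiv0$, the $t^0$ term of $\mathcal E_{r,s}$ is independent of $p$.
- The numbers $\hat c^{(r,\ell)}=\frac1N\sum_s\mathbf e(-s\ell/N)c_{r,s}$ satisfy $\hat c^{(r,\ell)}=\hat c^{(\ell,r)}$.

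By definition,
$$\Phi=qt^{1/N}p\prod(1-q^\ell t^\nu p^j)^{\hat c^{(N\nu,\ell)}(\nu\ell,j)} .$$
The product is over $\ell\in\mathbb Z_{\ge0}$, $\nu\in\frac1N\mathbb Z_{\ge0}$ and $j\in\mathbb Z$, with $j<0$ if $\ell=\nu=0$.

**Lemma 6.2.** *The coefficient of $q^{d-1}$ in $1/\Phi$ is a meromorphic Jacobi form of weight $\kappa$ and index $d-1$ for a subgroup of finite index. Its only poles are at lattice points and have order at most two. The series $[t^\nu](\Phi^{-1}|U)$ has type $(\nu,N_1,N_2)$. Moreover $\Delta_N(\tau/N)|U$ has order $1/N_1$ in $t$.*

*Proof.* Define the equivariant Hecke transforms
$$\mathsf H_n^{(a,b)}=\frac1n\sum_{e\ell=n}\ \sum_{s\bmod\ell}\mathcal E_{a\ell,\,be-as}\Big(\frac{e\tau+s}\ell,\ ez\Big).$$
With $v=(a,b)$, this is $\frac1n\sum_B\mathcal E_{v\,{\rm adj}(B)}|B$. The sum is over integral matrices of determinant $n$, modulo $SL_2(\mathbb Z)$ on the left. Hence $\mathsf H^v_n|U=\mathsf H_n^{vU}$, in weight $0$ and index $n$.

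For $\ell\in\mathbb Z$, let $C_e(\ell,\nu,j)$ be the mean over $s\in\mathbb Z$ of the periodic function $c_{a\ell,be-as}(\nu\ell,j)\,\mathbf e(s\nu)$. It vanishes unless $N_1\nu\in\mathbb Z$. Expanding gives
$$\sum_{n\ge1}q^n\mathsf H_n^{(a,b)}=\sum_{e\ge1}\frac1e\sum_{\ell\ge1,\,\nu\ge0,\,j}C_e(\ell,\nu,j)\,(q^\ell t^\nu p^j)^e .$$
For $(a,b)=(1,0)$ we have $C_e=\hat c^{(\ell,N\nu)}(\nu\ell,j)$. By the symmetry of $\hat c$, these are the exponents of $\Phi$. The prefactor of $\Phi$ and its factors with $\ell=0$ multiply to $q\Theta^2\Delta_N(\tau/N)$. Hence, for every $U$,
$$\Phi|U=q\,\Theta(t,p)^2\cdot\big(\Delta_N(\tau/N)|U\big)\cdot\exp\Big(-\sum_{n\ge1}q^n\mathsf H_n^{(a,b)}\Big).\tag{6.2}$$
This proves the assertions on modularity and poles.

Next we show that the prefactor in (6.2) supplies the missing terms with $\ell=0$. Fix $n=n_j$. Put $n'=\gcd(a,n)$ and $n''=n/n'$, and choose $s_0$ with $(a/n')s_0\equiv b\pmod{n''}$. Then
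$$\begin{pmatrix}1&0\\0&n\end{pmatrix}U\in SL_2(\mathbb Z)\begin{pmatrix}n'&s_0\\0&n''\end{pmatrix}.$$
So $\eta(\tau/n)|U$ is a constant multiple of $\eta((n'\tau+s_0)/n'')$.

Let $X_e(\nu)$ be the mean over $s$ of $n\,\mathbf 1_{n\mid be-as}\,\mathbf e(s\nu)$. It vanishes unless $n'\mid e$ and $n''\nu\in\mathbb Z$, and then it equals $n'\mathbf e(s_0\nu e/n')$. Therefore
$$\exp\Big(-\sum_{e\ge1,\ \nu>0}\frac{X_e(\nu)}e\,t^{\nu e}\Big)=\prod_{i\ge1}\Big(1-\mathbf e\big(i\,\tfrac{n'\tau+s_0}{n''}\big)\Big),$$
which is the product part of that eta function. The order of $\Delta_N(\tau/N)|U$ is $\sum_j\gcd(a,n_j)^2/(24n_j)$. By the list of the $n_j$, this equals $1/N_1$.

Now use the $t^0$ terms of the $\mathcal E_{r,s}$, both for $\ell=0$ and for $\nu=0$. We obtain
$$\Phi|U=u(q)\,t^{1/N_1}\Theta(q^{N_1},p)^2\exp\Big(-\sum_{e\ge1}\frac1e\sum_{\nu>0;\ \ell,j\in\mathbb Z}C_e(\ell,\nu,j)(q^\ell t^\nu p^j)^e\Big)$$
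for some nonzero $u\in\mathbb C((q))$.

For $l\in N_1\mathbb Z$, consider the substitution $(t,p)\mapsto(tp^{2l}q^{l^2},pq^l)$. It fixes $t^{1/N_1}\Theta(q^{N_1},p)^2$. On exponents it acts by
$$(\ell,\nu,j)\mapsto(\ell+jl+\nu l^2,\ \nu,\ j+2\nu l).$$
This preserves $4\nu\ell-j^2$, the parity of $j$, and $a\ell\bmod N$. So it preserves $C_e$.

Finally, $4\nu\ell-j^2\ge-1$ on the support of $C_e$. So each $t$-coefficient of the exponent is holomorphic on $\mathbb G_m$. The poles of $[t^\nu](\Phi^{-1}|U)$ thus come only from $\Theta(q^{N_1},p)^{-2}$, and the type is as claimed. ∎

### 6.3. Conclusion

Let $\mathcal D=Z^X+1/\Phi$. We first show that its $z^{-2}$ coefficient vanishes.

By (4.1) and (6.1), $[z^{-2}]Z^X$ is a series in $q$ times a series in $t$. By (6.2), the same holds for $[z^{-2}](-1/\Phi)$, since each $\mathcal E_{r,s}(\tau,0)$ is constant. By [BO, Theorem 0.1], these two products have the same nonzero leading coefficient in $q$ and the same nonzero leading coefficient in $t$. So they are equal.

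Suppose $\mathcal D\ne0$, and let $m-2$ be its order in $z$. Then $m\ge1$. Choose $d$ such that
$$\mathsf f(\tau)=\Delta_N(\tau/N)\cdot[z^{m-2}q^{d-1}]\mathcal D\neq0 .$$
The leading Laurent coefficient of a Jacobi form is modular. By Proposition 5.1 and Lemma 6.2, $\mathsf f$ is holomorphic on the upper half plane and modular of weight $m$ for a subgroup of finite index.

By Lemmas 6.1 and 6.2, every $[t^\nu](\mathcal D|U)$ has type $(\nu,N_1,N_2)$. It is also $O(z^{m-2})$. So (5.2) gives
$${\rm ord}_t(\mathsf f|U)\ge\frac m{2N_2}.$$

The proportion of matrices $U$ with $N\mid a$ is $1/I$, where $I=|\mathbb P^1(\mathbb Z/N)|$. The mean of ${\rm ord}_t(\mathsf f|U)$ over $U$ is therefore at least $m\,\frac{I+N-1}{2NI}$. The values are:

| $N$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|
| $I$ | 3 | 4 | 6 | 6 | 12 | 8 | 12 |
| $\frac{I+N-1}{2NI}$ | $\frac13$ | $\frac14$ | $\frac3{16}$ | $\frac16$ | $\frac{17}{144}$ | $\frac18$ | $\frac{19}{192}$ |

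Every entry of the last row exceeds $\frac1{12}$. But the valence formula, applied to the product of the $\mathsf f|U$ over cosets, bounds the mean by $m/12$. This contradiction proves Theorem A. ∎

## 7. Proof of Theorem B

Let $N=2$, so that $L=E_8(2)$ and $g=-1$ on $L$. The Weyl group of $E_8$ has three orbits on $L^*/L$: zero, the $135$ nonzero classes with $\mu^2/2\in\mathbb Z$, and the remaining $120$ classes. Call the corresponding series $Z_0,Z_+,Z_-$. By (2.3), $Z^{\rm untw}=Z_0$.

The set $\rho+M$ consists of two cosets of $L$, according to the parity of $m$ in $\gamma_m$. Both are nonzero, because $\rho\notin R^*$. The exponent of $t$ is $(m-1)/2$. So $Z^X=Z_++Z_-$, and $Z_+$ is the part of $Z^X$ with integral powers of $t$.

For $\mu\ne0$ put $\epsilon=\mathbf e(\mu^2/2)$. The sums of the character $\mathbf e((\mu,\cdot))$ over the three orbits are $1$, $8\epsilon-1$ and $-8\epsilon$. With $\mathsf S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, Proposition 5.1 gives $Z^X|\mathsf S=\frac18(Z_0-Z_+)$. Hence
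$$Z^{\rm untw}=Z_++8\,Z^X|\mathsf S .\tag{7.1}$$

The remaining theta computation is essentially that of [FKN]. With the genus two theta constants of [BO, §2.5], let
$$Y=(\theta_{0000}\theta_{0001}\theta_{0010}\theta_{0011})^2,\qquad T=(\theta_{0100}\theta_{0110})^4/256,\qquad W=\chi_{10}/Y .$$
The form $W$ is the Borcherds product of $\mathcal E_{0,1}=8\,\theta_2(\tau,z)^2/\theta_2(\tau,0)^2$ (see [AI] and [CG], where $W=\nabla_3^2$). That is,
$$W=q\,\Theta^2\Delta_2(\tau)\exp\Big(-\sum_nq^n\mathsf H_n^{(0,1)}\Big).$$
Since $\Delta_2(\tau/2)|\mathsf S=16\Delta_2(\tau)$, formula (6.2) gives $\Phi|\mathsf S=16W$. By Theorem A and the theta transformation law,
$$Z^X|\mathsf S=-\frac Y{16\chi_{10}},\qquad Z^X=-\frac{(\theta_{0000}\theta_{0010}\theta_{0100}\theta_{0110})^2}{16\chi_{10}} .$$

The shift $\tau\mapsto\tau+1$ negates $(\theta_{0100}\theta_{0110})^2$ and replaces $\theta_{0000}\theta_{0010}$ by $\theta_{0001}\theta_{0011}$. Riemann's relation
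$$(\theta_{0000}\theta_{0010})^2-(\theta_{0001}\theta_{0011})^2=(\theta_{0100}\theta_{0110})^2$$
then gives $Z_+=-8T/\chi_{10}$. By (7.1),
$$Z^{\rm untw}=-\frac{Y+16T}{2\chi_{10}} .$$

Finally, in terms of two further generators $\mathsf x,\mathsf z$, [BO, §2.5] gives
$$F_4=\frac{\mathsf x^2+3Y+3072\mathsf z+960T}{960},\qquad G_4=\frac{\mathsf x^2}{120}-\frac{3Y}{80}-\frac{12\mathsf z}5,\qquad E_4^{(2)}(2Z)=\frac{\mathsf x^2+3Y}4-192\mathsf z .$$
Substituting, $-8F_4+8G_4-\frac7{30}E_4^{(2)}(2Z)=-\frac12Y-8T$. This proves Theorem B. ∎
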